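# Stability under localized perturbations of periodic waves in Hamiltonian PDEs near the harmonic and soliton limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benzoni-Gavage, Mietka and Rodrigues determined the co-periodic stability of nondegenerate periodic waves of small amplitude or long wavelength, for a class of Hamiltonian PDEs containing quasilinear Korteweg–de Vries equations and Euler–Korteweg systems. Here the restriction to co-periodic perturbations is lifted, at the spectral and linear levels. Let $\mathcal M$ be the Boussinesq momentum of a solitary wave of speed $c$. We prove that the nearby periodic waves of large period are spectrally stable for all Floquet exponents if and only if $\mathcal M''(c)>0$. In that case their linearized flow on the line is bounded in a space-modulated energy norm, uniformly in time and in the period. In the critical case $\mathcal M''(c)=0$ they are unstable under perturbations of twice their period. Waves of small amplitude are shown to be spectrally and linearly stable whenever the limiting state is strictly hyperbolic and an explicit Benjamin–Feir index is positive. Both stability results come from a positive quadratic invariant of the linearized flow, whose construction does not use integrability.

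## 1 Introduction

In [BMR20], building on [BMR16], Benzoni-Gavage, Mietka and Rodrigues studied the periodic traveling waves of a large class of Hamiltonian PDEs in two regimes: the *harmonic limit*, where the amplitude vanishes, and the *soliton limit*, where the period diverges. They showed that nondegenerate small waves are orbitally stable. They also showed that long waves are orbitally stable if $\mathcal M''(c)>0$ and spectrally unstable if $\mathcal M''(c)<0$. These stability statements concern only perturbations having the period of the wave, that is, the single Floquet exponent $\xi=0$. A localized perturbation excites all Floquet exponents. Our purpose is to decide stability for all of them.

A necessary condition for such stability is the weak hyperbolicity of the modulated equations [BNR]. It was worked out in both limits in [BMR21], and in [AR] for Schrödinger equations. This condition only concerns the tangents to the spectrum at the origin, and does not by itself give stability. Complete answers are known for some integrable equations. The cnoidal waves of KdV are spectrally stable [BD] and linearly stable [R], and Bukieda and de Rijk [BdR] have recently proved their nonlinear stability under localized perturbations, by means of a higher conserved quantity from [DK].

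Consider first long waves. Unstable eigenvalues of a solitary wave are inherited by nearby periodic waves [G97], and finer results on the convergence of spectra are in [SS, YZ]. Parker and Sandstede [PS] analyzed the small eigenvalues of periodic multi-pulses, and Courant [C] proved instability for two-pulse periodic waves in the present class. Stability is a different matter. The translational eigenvalue of the solitary wave is embedded in its essential spectrum, and one must exclude exponentially small growth rates uniformly as $\xi\to0$. To our knowledge, full spectral stability of long waves in this class was known only in integrable cases.

Our principal result, Theorem 2, proves it for the whole class under the sole condition $\mathcal M''(c)>0$, along with a bound on the linearized flow that does not deteriorate with the period. It also settles the case $\mathcal M''(c)=0$, left open in [BMR20], so that the condition is necessary and sufficient. The critical instability cannot be obtained from [G97], since critical solitary waves of generalized KdV equations have no unstable eigenvalue (see [CCP]).

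More was known about small waves. Spectral stability was proved in [GH] for the defocusing cubic Schrödinger equation, and in [HK, ARS] for semilinear generalized KdV equations free of Benjamin–Feir instability. For the latter, [ARS] also gives linear stability and dispersive decay. Theorem 1 extends spectral and linear stability to quasilinear equations and to Euler–Korteweg systems.

The method is as follows. The eigenvalue problem is a Hermitian pencil $L-\omega K$, as in [KM], and the Hessian $L$ has exactly two negative directions when $\xi\ne0$. We show that one real value of $\omega$ on each side of zero at which only one negative direction remains is enough to produce a positive conserved form. This form is given by a definitizing polynomial, a classical device of Krein and Langer [L]. It plays the part that higher conservation laws play in [DK, HLP]. The new points are its uniform control in a space-modulated norm and the way the two values of $\omega$ are found. For long waves, cutting the translation mode at the troughs reduces the latter question to the coercivity property of Grillakis, Shatah and Strauss [GSS]. We make no claim about decay or nonlinear stability.

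Section 2 contains the setting and the statements. The conserved form is built in Section 3 for waves of any size, and Section 4 deals with the two limits. Two computations are deferred to the appendix.

## 2 Setting and main results

### 2.1 Equations and wave profiles

We consider the systems of [BMR20],
$$\partial_tU=\partial_x\big(B\,\delta\mathcal H[U]\big),\qquad \mathcal H=f(v)+\tfrac12\kappa(v)v_x^2+\tfrac12\tau(v)u^2,\tag{1}$$
with $U\in\mathbb R^N$, under the following standing assumption.

**Assumption 1.** The functions $f$, $\kappa>0$, $\tau>0$ are smooth on an open interval, and $b\ne0$. Either $N=2$, $U=(v,u)$ and $B=\begin{pmatrix}0&b\\ b&0\end{pmatrix}$, or $N=1$, $U=v$ and $B=b$.

When $N=1$, all terms containing $u$, $\tau$ or the function $g$ below are to be dropped.

Let $\mathcal Q(U)=\frac12U\cdot B^{-1}U$. Profiles $\underline U$ of waves of speed $c$ solve, for some $\lambda\in\mathbb R^N$, the Euler–Lagrange equations of
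$$\mathcal H+c\mathcal Q+\lambda\cdot U=\tfrac12\kappa(v)v_x^2-\mathcal W(v)+\tfrac12\tau(v)\big(u-g(v)\big)^2 .$$
Here $\mathcal W=-f-cv^2/(2b)-\lambda v$ if $N=1$. If $N=2$, then $g=-(cv/b+\lambda_2)/\tau$ and $\mathcal W=-f+\frac12\tau g^2-\lambda_1v$. Thus, for some constant $\mu$,
$$\tfrac12\kappa(\underline v)\underline v_x^2+\mathcal W(\underline v)=\mu,\qquad \underline u=g(\underline v).\tag{2}$$
A nonconstant periodic profile of least period $\Xi=2\ell$ is translated so that $\underline v$ is even and decreasing on $(0,\ell)$. We set
$$I=(-\ell,\ell),\qquad \varepsilon=\kappa(\underline v(\ell))\,\underline v_{xx}(\ell)=-\mathcal W'(\underline v(\ell))>0 .$$

### 2.2 Notions of stability

For an interval $J$, the energy space $X(J)$ is $H^1(J)\times L^2(J)$ if $N=2$ and $H^1(J)$ if $N=1$, with complex values. In the moving frame, the linearization of (1) is $\partial_tV=\mathcal AV$ with $\mathcal A=B\partial_xL$. The operator $L$ is associated with the form
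$$L[V]=\int\kappa(\underline v)|v_x|^2+q|v|^2+\tau(\underline v)\,|u-g'(\underline v)v|^2\,dx,\qquad V=(v,u),\tag{3}$$
where $q=-\mathcal W''(\underline v)-\frac12\kappa''(\underline v)\underline v_x^2-\kappa'(\underline v)\underline v_{xx}$. The scalar operator $S=-\partial_x\kappa(\underline v)\partial_x+q$ annihilates $\underline v_x$.

By Floquet theory [G93], the spectrum of $\mathcal A$ on the line consists of those $z$ for which $\mathcal AV=zV$ has a nonzero solution with
$$V(x+\Xi)=e^{i\xi}V(x)\tag{4}$$
for some real $\xi$. For each $\xi$ these eigenvalues are isolated, and they depend continuously on $\xi$. The wave is *spectrally stable* if all of them, for all $\xi$, are purely imaginary.

Since a localized perturbation shifts the crests by different amounts, we measure it with
$$\|V\|_{\rm mod}^2=\inf_{a\in\ell^2(\mathbb Z)}\Big\{\Big\|V-\sum_ja_j\,\underline U_x\mathbf 1_{I+j\Xi}\Big\|_{X(\mathbb R)}^2+\varepsilon^2\sum_j|a_{j+1}-a_j|^2\Big\}.$$
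This is a discrete version of the space-modulated norm of [JNRZ, R, ARS], in which a phase function is replaced by one shift per cell. We call the wave *linearly stable with constant $C$* if $\mathcal A$ generates a $C^0$ group on $X(\mathbb R)$ and
$$\|e^{t\mathcal A}V\|_{\rm mod}\le C\,\|V\|_{\rm mod}\qquad\text{for all }t\in\mathbb R,\ V\in X(\mathbb R).$$

### 2.3 Statements

We fix $(c,\lambda)$ and let $\mu$ vary.

For the harmonic limit, let $v_0$ satisfy $\mathcal W'(v_0)=0<\mathcal W''(v_0)$. Denote by $\mathcal W_j,\kappa_j,\tau_j,g_j$ the $j$-th derivatives at $v_0$, and put $k_0=\sqrt{\mathcal W_2/\kappa_0}$. If $N=2$, let
$$h=\tau_0g_1^2-\mathcal W_2=f''(v_0)+\tfrac12\tau_2g_0^2 .$$
The inequality $h>0$ expresses the strict hyperbolicity of the dispersionless system at the limiting state [BMR20, Appendix A]. When it holds, we set $\vartheta=\mathcal W_2g_2/g_1$ and $\varpi=\mathcal W_2^2/(\tau_0g_1^2)$. If $N=1$, we set $\vartheta=\varpi=0$ and regard the condition $h>0$ as satisfied. Define
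$$\Delta=2\kappa_2k_0^2-\mathcal W_4-\frac{(\mathcal W_3-3\kappa_1k_0^2)^2}{3\mathcal W_2}+\frac{2(\mathcal W_3-\kappa_1k_0^2+\vartheta)^2}{3\mathcal W_2+\varpi}.\tag{5}$$

**Theorem 1.** *The periodic waves of sufficiently small amplitude about $v_0$ are*

1. *spectrally and linearly stable if $h>0$ and $\Delta>0$;*
2. *spectrally unstable if $h<0$, or if $h>0$ and $\Delta<0$.*

For $N=1$ and $\kappa\equiv1$, the number $3\mathcal W_2\Delta=\mathcal W_3^2-3\mathcal W_2\mathcal W_4$ is the index of [ARS]. The instabilities in the second item are the modulational ones studied in [BMR21]. We include their short proof to show that the first item is sharp, apart from the cases $h=0$ and $\Delta=0$, which we do not treat.

For the soliton limit we assume only that a nondegenerate homoclinic loop exists.

**Assumption 2.** There are $v_s<v^s$ such that $\mathcal W(v_s)=\mathcal W(v^s)=:\mu_s$, $\mathcal W<\mu_s$ on $(v_s,v^s)$, $\mathcal W'(v_s)=0$, $\mathcal W''(v_s)<0$ and $\mathcal W'(v^s)>0$.

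Dark solitons reduce to this case through $U\mapsto-U$. Let $U^\infty$ be the even solitary profile and $U_s$ its endstate. The Boussinesq momentum $\mathcal M(c)$ is the integral of $\mathcal H+c\mathcal Q+\lambda\cdot U+\mu_s$ along $U^\infty$. It is differentiated at fixed endstate, which gives $\mathcal M'(c)=\int_{\mathbb R}\mathcal Q(U^\infty-U_s)\,dx$ [BMR20, §3.3.2]. For small $\mu_s-\mu>0$, equation (2) has a periodic solution oscillating between a point $v_2$ near $v_s$ and a point $v_3$ near $v^s$.

**Theorem 2.** *Under Assumption 2, the following holds for these periodic waves when $\mu_s-\mu>0$ is small enough.*

1. *If $\mathcal M''(c)>0$, they are spectrally stable, and linearly stable with a constant independent of $\mu$.*
2. *If $\mathcal M''(c)\le0$, they are spectrally unstable: $\mathcal A$ has an eigenvalue of positive real part with Floquet exponent $\xi=\pi$.*

As an example, take $v_t+(v^{p+1}+v_{xx})_x=0$ with $p\ge 1$ an integer, $c>0$ and $\lambda=0$. Then $\mathcal M'(c)$ is a positive multiple of $c^{2/p-1/2}$. The long positive waves are therefore stable exactly when $p\le3$. This covers both the non-integrable case $p=3$ and the critical case $p=4$.

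## 3 Construction of a conserved form

In this section the periodic wave is arbitrary and $\xi\in(0,2\pi)$.

### 3.1 The truncated translation mode

**Notation.** We write $\|\cdot\|$ for the norm of $X(I)$. The $L^2(I)$ product $\langle\cdot,\cdot\rangle$ is linear in its first argument. Hermitian forms are identified with operators into the antidual, and we write $L(V,W)=\langle LV,W\rangle$ and $L[V]=L(V,V)$. On $X(I)$, the form $L$ is (3) integrated over $I$.

Let $X_\xi=\{V\in X(I):v(\ell)=e^{i\xi}v(-\ell)\}$. Under condition (4), $\partial_x$ is invertible, and we set $K=i(B\partial_x)^{-1}$. This is the compact self-adjoint operator on $L^2(I)$ that acts as $B^{-1}/k$ on the mode $e^{ikx}$, $k\in(\xi+2\pi\mathbb Z)/\Xi$. The equation $\mathcal AV=i\omega V$ becomes
$$P(\omega)V=0,\qquad P(\omega)=L-\omega K:X_\xi\to X_\xi^* .$$
The operator $P(\omega)$ is a compact perturbation of a coercive one, and its adjoint is $P(\bar\omega)$. Non-real eigenvalues $\omega$ thus come in conjugate pairs, and any of them implies instability.

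Let $\psi$ be the restriction of $\underline U_x$ to $I$. It vanishes at $\pm\ell$, so it belongs to $X_\xi$ for every $\xi$. Put
$$\sigma=2\varepsilon\sin(\xi/2),\qquad\gamma(V)=e^{-i\xi/2}v(\ell),\qquad R=B^{-1}\big(\underline U-\underline U(\ell)\big).$$
An integration by parts gives $L(V,\psi)=\varepsilon\,(v(\ell)-v(-\ell))=i\sigma\gamma(V)$. Since $R$ vanishes at $\pm\ell$, we have $K\psi=iR$. Moreover $\gamma(\psi)=0$, and $\langle\psi,R\rangle=0$ by parity. For real $\omega$, $a\in\mathbb C$ and $W\in X_\xi$, we obtain the exact formula
$$P(\omega)[a\psi+W]=P(\omega)[W]+2\operatorname{Re}\Big(i\bar a\,\big(\sigma\gamma(W)+\omega\langle W,R\rangle\big)\Big).\tag{6}$$
Since $\sigma\le\varepsilon\operatorname{dist}(\xi,2\pi\mathbb Z)$, we also have
$$\sigma\,\|K\|_{L^2\to L^2}\le\varepsilon\,\Xi/|b| .\tag{7}$$

We equip $X_\xi$ with the Hilbert norm
$$\|V\|_\xi^2=\min_{a\in\mathbb C}\big(\|V-a\psi\|^2+\sigma^2|a|^2\big).$$
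It is at most $\|V\|$, and is equivalent to $\|V\|$ for fixed $\xi$. Let $\check V(\xi,x)=\sum_je^{-ij\xi}V(x+j\Xi)$ be the Bloch transform of $V\in X(\mathbb R)$. Parseval's identity, followed by minimization for each $\xi$, gives
$$\|V\|_{X(\mathbb R)}^2=\int_0^{2\pi}\|\check V(\xi)\|^2\frac{d\xi}{2\pi},\qquad\|V\|_{\rm mod}^2=\int_0^{2\pi}\|\check V(\xi)\|_\xi^2\frac{d\xi}{2\pi}.\tag{8}$$

The function $\underline v_x$ solves the Dirichlet problem for $S$ on $I$ and has one interior zero. By Sturm's theorem, that problem has exactly one negative eigenvalue. We can therefore choose $G\in X(I)$, with first component vanishing at $\pm\ell$, such that $L[G]=-1$. We call a constant *admissible* if it depends only on $b$ and on upper bounds for
$$1/\ell,\quad\varepsilon\Xi,\quad\|R\|_{L^2(I)},\quad\|G\|,\quad\text{and the sup norms of the coefficients in (3).}\tag{9}$$
In particular, it does not depend on $\xi$.

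**Lemma 1.** *There is an admissible $C$ with the following properties.*

1. *$L:X_\xi\to X_\xi^*$ is invertible, and is nonnegative on a subspace of codimension two.*
2. *There is a two-dimensional subspace $\Pi\subset X_\xi$ on which $L[V]\le-\|V\|_\xi^2/C$.*
3. *If $\omega$ is real and $|\omega|\le A\sigma$, then $|P(\omega)[V]|\le C(1+A)\|V\|_\xi^2$ on $X_\xi$.*

*Proof.* The monodromy matrix of $Sv=0$ has determinant one and, because of $\underline v_x$, the eigenvalue one. So $e^{i\xi}$ is not a Floquet multiplier, and $L$ is injective, hence invertible. On the hyperplane $\ker\gamma$ we recover the Dirichlet problem, which has one negative direction. This proves the first item.

Choose $Z\in X_\xi$ of admissible norm with $\gamma(Z)=1$, for instance piecewise affine and supported near $\pm\ell$. Replacing $Z$ by $Z+L(Z,G)G$, we may assume $L(Z,G)=0$. Put
$$t=\tfrac12(1+L[Z]),\qquad\widetilde G=Z-\frac{it}{\sigma}\psi .$$
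By (6), $L[\widetilde G]=L[Z]-2t=-1$. Moreover $L(G,\widetilde G)=0$ and $\|\widetilde G\|_\xi^2\le\|Z\|^2+t^2$. The span $\Pi$ of $G$ and $\widetilde G$ satisfies the second item.

The third item follows from (6) and (7) by minimizing over $a$. ∎

### 3.2 A stability criterion

**Proposition 1.** *Suppose there are $A,\theta>0$ such that, for every $\xi\in(0,2\pi)$, one can find $\omega\in(0,A\sigma]$ and a hyperplane $H\subset X_\xi$ with*
$$P(\omega)[V]\ge\theta\,\|V\|_\xi^2\qquad\text{for all }V\in H.\tag{10}$$
*Then the wave is spectrally and linearly stable, with a constant depending only on $A$, $\theta$ and admissible constants.*

*Proof.* Fix $\xi$, and let $(\omega_+,H_+)$ be given by the hypothesis. Complex conjugation maps $X_{2\pi-\xi}$ isometrically onto $X_\xi$, preserves the form $L$ and reverses the sign of the form $K$. The hypothesis at $2\pi-\xi$ thus provides $\omega_-\in[-A\sigma,0)$ and a hyperplane $H_-\subset X_\xi$ that also satisfy (10).

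Let $T=L^{-1}K$. It is bounded and injective on $X_\xi$, and symmetric for the form $L$. Define the Hermitian form
$$E(V,W)=L\big((1-\omega_+T)(1-\omega_-T)V,\,W\big).$$
We claim that
$$\theta\,\|V\|_\xi^2\le E[V]\le C\,\|V\|_\xi^2,\tag{11}$$
where $C$ depends only on $A$ and admissible constants.

Put $\alpha=\omega_+/(\omega_+-\omega_-)$, $\beta=1-\alpha$ and $r=\sqrt{-\omega_+\omega_-}$. Then $\beta\omega_++\alpha\omega_-=0$ and $\alpha\omega_++\beta\omega_-=\omega_++\omega_-$. For $V,Z\in X_\xi$ set
$$V_+=\sqrt\alpha\,V+\sqrt\beta\,Z,\qquad V_-=\sqrt\beta\,V-\sqrt\alpha\,Z,$$
so that $\|V_+\|_\xi^2+\|V_-\|_\xi^2=\|V\|_\xi^2+\|Z\|_\xi^2$. Expanding, we find
$$\begin{aligned}P(\omega_+)[V_+]+P(\omega_-)[V_-]&=L[V]-(\omega_++\omega_-)K[V]-2r\operatorname{Re}K(V,Z)+L[Z]\\&=E[V]+L[Z-rTV].\end{aligned}\tag{12}$$

*Lower bound.* The form $L=\beta P(\omega_+)+\alpha P(\omega_-)$ is nonnegative on $H_+\cap H_-$, so $\Pi\cap H_+\cap H_-=\{0\}$. The two linear forms defining $H_\pm$ therefore map $\Pi$ bijectively onto $\mathbb C^2$. Given $V$, we can then choose $Z\in rTV+\Pi$ such that $V_+\in H_+$ and $V_-\in H_-$. Since $L[Z-rTV]\le0$, (10) and (12) give $E[V]\ge\theta\|V\|_\xi^2$.

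*Upper bound.* Now let $Z$ be the $L$-orthogonal projection of $rTV$ onto $\Pi$. Then $L[Z-rTV]\ge0$, for otherwise $L$ would have three negative directions. By (12) and Lemma 1, and since $|\omega_++\omega_-|$ and $r$ are at most $A\sigma$,
$$E[V]\le C\|V\|_\xi^2+C\|V\|_\xi\|Z\|_\xi-\|Z\|_\xi^2/C .$$
Maximizing the right-hand side over $\|Z\|_\xi$ completes the proof of (11).

*Conclusion.* The form $E$ is thus an equivalent scalar product on $X_\xi$, for which $T$ is self-adjoint and injective. The realization of $\mathcal A$ in $X_\xi$ is $\mathcal A_\xi=iT^{-1}$. It is skew-adjoint for $E$, so its spectrum is purely imaginary. By continuity the same holds at $\xi=0$, and the wave is spectrally stable. By Stone's theorem and (11),
$$\|e^{t\mathcal A_\xi}V\|_\xi\le\sqrt{C/\theta}\;\|V\|_\xi .\tag{13}$$

It remains to assemble these groups. Take $\chi\in C_c^\infty(I)$ with $\langle\psi,\chi\rangle=1$. Then $\|V\|\le C'(\|V\|_\xi+|\langle V,\chi\rangle|)$ with $C'$ independent of $\xi$. Along the flow, for any $a$,
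$$\tfrac{d}{dt}\langle V,\chi\rangle=-L(V,B\chi_x)=-L(V-a\psi,B\chi_x),$$
and this is $O(\|V\|_\xi)$. Hence $e^{t\mathcal A_\xi}$ is $O(1+|t|)$ for the norm $\|\cdot\|$, uniformly in $\xi$. The direct integral of these groups is therefore a $C^0$ group on $X(\mathbb R)$, with generator $\mathcal A$. Linear stability follows from (8) and (13). ∎

## 4 Proofs of the main results

### 4.1 Stability or instability in the harmonic limit

We prove Theorem 1. As recalled in Appendix A, the small waves are $\underline U(x)=U_\delta(k_\delta x)$ with $\delta>0$. Here $U_\delta$ is even and $2\pi$-periodic, its first component is $v_0+\delta\cos y+O(\delta^2)$, and $\delta$ is exactly the coefficient of $\cos y$. The pair $(U_\delta,k_\delta)$ is smooth near $\delta=0$, with $k_{-\delta}=k_\delta$ and $U_{-\delta}=U_\delta(\cdot+\pi)$.

We set $y=k_\delta x$ and $\xi\equiv2\pi\zeta$ modulo $2\pi$. We factor $e^{i\zeta y}$ out of the unknown and divide all forms by $\Xi$. They then act on a fixed space of $2\pi$-periodic functions.

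*Step 1. The limiting symbol.* At $\delta=0$, on the mode of wavenumber $k\in k_0(\zeta+\mathbb Z)$ and with $s=\omega/k$ real, the form $P(\omega)$ equals
$$p(k,s)\,|v|^2+\tau_0\Big|u-\Big(g_1+\frac{s}{b\tau_0}\Big)v\Big|^2,\qquad p(k,s)=\kappa_0k^2-\mathcal W_2-m(s).\tag{14}$$
Here $m(s)=s/b$ if $N=1$, and $m(s)=2g_1s/b+s^2/(b^2\tau_0)$ if $N=2$. For $N=2$ the roots of $p(k,\cdot)$ are
$$s_\pm(k)=-b\tau_0g_1\pm|b|\sqrt{\tau_0(h+\kappa_0k^2)} .$$

If $h<0$, fix $\zeta>0$ so small that these roots are not real at $k=k_0\zeta$. The compact operator $T=L^{-1}K$ then has a non-real eigenvalue at $\delta=0$. It depends continuously on $\delta$, so small waves are unstable.

From now on $h>0$, so that $m'(0)\ne0$. The reflection $x\mapsto-x$ changes the signs of $b$ and $c$ and leaves $\mathcal W$ and $g$ unchanged. We may therefore assume $m'(0)>0$. If $N=1$, set $s_+(k)=b(\kappa_0k^2-\mathcal W_2)$ and $s_-=-\infty$.

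In both cases, (14) is positive definite exactly when $s_-(k)<s<s_+(k)$. The function $s_-$ is negative, and $|s_-|$ is nondecreasing in $|k|$. The function $\Omega(k)=ks_+(k)$ is strictly convex on $[0,\infty)$ and vanishes at $0$ and $k_0$.

*Step 2. Floquet exponents away from zero.* Let $\zeta\in[\zeta_0,1-\zeta_0]$, where $\zeta_0>0$ will be fixed in Step 4, and let $k_*=k_0(1-\zeta)$. Apart from $k_0\zeta$, the wavenumbers are $2k_0-k_*,\,3k_0-k_*,\dots$ and $-k_*,\,-k_*-k_0,\dots$. The form (14) is positive definite on all of them provided
$$0<-\Omega(k_*)<\omega<\min\big\{\Omega(2k_0-k_*),\ k_*|s_-(k_*)|\big\}.$$
Such an $\omega$ exists. Indeed $\Omega(k_*)+\Omega(2k_0-k_*)>2\Omega(k_0)=0$ by convexity, and $s_-(k_*)<s_+(k_*)<0$.

Take for $\omega$ the midpoint of this interval. At $\delta=0$, the form $P(\omega)$ is then coercive for $\|\cdot\|$, uniformly in $\zeta$, on the hyperplane where the zeroth Fourier coefficient of $v$ vanishes. This persists for small $\delta$, and gives (10) in this range.

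*Step 3. Reduction near $\zeta=0$.* Let $\zeta$ be small, of either sign, and put $\omega=sk_\delta\zeta$. Then $\omega K$ multiplies the $n$-th Fourier coefficient by $s\zeta(\zeta+n)^{-1}B^{-1}$. Hence $P=P(\delta,\zeta,s)$ extends smoothly to $\zeta=0$, where $\omega K$ becomes $sB^{-1}$ times the mean value. We use two values of $s$:
$$s_g=2\mathcal W_2/m'(0)>0,\qquad\text{and a fixed }s_1\in\big(s_-(0),s_+(0)\big)\subset(-\infty,0).$$
They satisfy $p(0,s_g)<0<p(0,s_1)$.

Let $X^1$ be the subspace where $v$ has no $\cos y$ or $\sin y$ component. By (14), for $(\delta,\zeta)$ small, the restriction of $P$ to $X^1$ is invertible for $s$ near $s_g$ or $s_1$. For $s=s_1$ it is coercive. For $s=s_g$ it is coercive on the hyperplane of $X^1$ where $v$ has zero mean.

Let $V_1,V_2$ be the vectors such that $PV_j$ vanishes on $X^1$, and whose first components have $(\cos y,\sin y)$ coefficients $(1,0)$ and $(0,1)$ respectively. Let $M_{jk}=P(V_j,V_k)$. For real $s$,
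$$P[a_1V_1+a_2V_2+W]=M[(a_1,a_2)]+P[W],\qquad W\in X^1.\tag{15}$$
Both $y\mapsto-y$ and complex conjugation change $\zeta$ into $-\zeta$, and $y\mapsto y+\pi$ changes $\delta$ into $-\delta$. So $M$ is even in $\delta$, its diagonal is even in $\zeta$, and $M_{12}$ is purely imaginary and odd in $\zeta$. At $\zeta=0$, the operator $P$ annihilates $\partial_yU_\delta$, whence $V_2=-\partial_yU_\delta/\delta$ and $M_{22}=0$ there. Consequently
$$M=\begin{pmatrix}\mathfrak a&i\zeta\mathfrak b\\-i\zeta\mathfrak b&\zeta^2\mathfrak c\end{pmatrix},$$
with $\mathfrak a,\mathfrak b,\mathfrak c$ smooth, even in $\delta$ and in $\zeta$, and holomorphic in $s$.

At $\delta=0$, (14) gives $M_{11}=M_{22}=\frac14(\phi(\zeta)+\phi(-\zeta))$ and $M_{12}=\frac i4(\phi(\zeta)-\phi(-\zeta))$, where
$$\phi(\zeta)=p\Big(k_0(1+\zeta),\frac{s\zeta}{1+\zeta}\Big)=m'(0)(s_g-s)\,\zeta+\phi_2(s)\,\zeta^2+O(\zeta^3).$$
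Here $\phi_2(s)=\mathcal W_2+m'(0)s-\frac12m''(0)s^2$. In particular $\phi_2(s_g)=3\mathcal W_2-\varpi>0$, since $h>0$ implies $\varpi<\mathcal W_2$. With $\varrho=\delta^2+\zeta^2$, we obtain
$$\begin{aligned}\mathfrak a&=\tfrac18D(s)\delta^2+\tfrac12\phi_2(s)\zeta^2+O(\varrho^2),\\ \mathfrak b&=\tfrac12m'(0)(s_g-s)+O(\varrho),\qquad\mathfrak c=\tfrac12\phi_2(s)+O(\varrho).\end{aligned}\tag{16}$$
The coefficient $D$ is computed in Appendix A, where we find $D(s_g)=\Delta$.

*Step 4. The case $\Delta>0$.* In the variables $(a_1,\zeta a_2)$, the matrix $M$ becomes
$$\widetilde M=\begin{pmatrix}\mathfrak a&i\mathfrak b\\-i\mathfrak b&\mathfrak c\end{pmatrix}.$$
By (16), there is $\zeta_0>0$ such that the following holds for $|\zeta|\le\zeta_0$ and small $\delta$.

- If $s=s_g$, then $\mathfrak c\ge1/C$ and $\det\widetilde M\ge\varrho/C$.
- If $s=s_1$, then $\det\widetilde M\le-1/C$.

Fix such a $\delta>0$, small enough for Step 2. Constants may now depend on $\delta$, but not on $\zeta$. We have $e^{i\zeta y}V_2=-\psi/(\delta k_\delta)+O(\zeta)$ in $X(I)$, and $\sigma$ is comparable to $|\zeta|$. Therefore
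$$\|a_1V_1+a_2V_2+W\|_\xi^2\le C\big(|a_1|^2+\zeta^2|a_2|^2+\|W\|^2\big).\tag{17}$$

For $0<\zeta\le\zeta_0$, take $s=s_g$. The matrix $\widetilde M$ is uniformly positive definite. By (15) and (17), (10) holds on the hyperplane where the first component of $W$ has zero mean.

For $-\zeta_0\le\zeta<0$, take $s=s_1$. Now $P$ is coercive on all of $X^1$, and $\widetilde M$ has an eigenvalue bounded below by a positive constant. So (10) holds on the hyperplane where $(a_1,\zeta a_2)$ lies in the corresponding positive direction.

In both cases $0<\omega\le A\sigma$ for some $A$. Together with Step 2 this covers all $\xi\in(0,2\pi)$, and Proposition 1 applies.

*Step 5. The case $\Delta<0$.* Take $\zeta=\delta^2$ and $s=s_g+\delta z$. By (16), as $\delta\to0$,
$$\delta^{-2}\det\widetilde M\longrightarrow\tfrac1{16}\phi_2(s_g)\Delta-\tfrac14m'(0)^2z^2,$$
locally uniformly in $z\in\mathbb C$. The limit has non-real roots. By Hurwitz's theorem, $M$ is singular for some non-real $s$, and then so is $P$. This completes the proof of Theorem 1. ∎

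### 4.2 Stability in the soliton limit

In the rest of Section 4, Assumption 2 holds, $\mu_s-\mu>0$ is small, and constants are independent of $\mu$ and $\xi$.

Let $L^\infty$ be the operator (3) on $\mathbb R$ associated with $U^\infty$. Set
$$\nu=\sqrt{-\mathcal W''(v_s)/\kappa(v_s)},\qquad R^\infty=B^{-1}(U^\infty-U_s),\qquad Y=\partial_cU^\infty,$$
the derivative being taken at fixed endstate. The functions $R^\infty$ and $Y$ are even. By the standard asymptotics at a saddle point, they and their derivatives are $O(e^{-\nu|x|})$ and $O((1+|x|)e^{-\nu|x|})$ respectively. Differentiating the profile equation and the formula for $\mathcal M'$ gives
$$L^\infty U^\infty_x=0,\qquad L^\infty Y=-R^\infty,\qquad\mathcal M''(c)=\int_{\mathbb R}Y\cdot R^\infty\,dx.\tag{18}$$
The next lemma is proved in Appendix B.

**Lemma 2.** *The numbers $\varepsilon$, $\sqrt{\mu_s-\mu}$ and $e^{-\nu\ell}$ are comparable, and*
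$$|\partial_x^j(\underline U-U^\infty)(x)|\le C\min\{1,\varepsilon^2e^{\nu|x|}\},\qquad x\in\mathbb R,\quad j=0,1,2.$$

Fix a real odd $\chi\in C_c^\infty(\mathbb R)$ with $\int U^\infty_x\cdot\chi\ne0$. The following lemma transfers the coercivity argument of [GSS] to one cell, with no boundary condition.

**Lemma 3.** *Let $Y_*\in X(\mathbb R)$ satisfy $L^\infty[Y_*]<0$ and $F:=L^\infty Y_*\in L^2(\mathbb R)$. Then, for $\mu$ close to $\mu_s$,*
$$L[W]+C|\langle W,F\rangle|^2\ge\|W\|^2/C\qquad\text{for all }W\in X(I)\text{ with }\langle W,\chi\rangle=0 .$$

*Proof.* Since $v^\infty_x$ has one zero, Sturm's theorem shows that $L^\infty$ has one negative direction and that its kernel is spanned by $U_x^\infty$. The space $F^\perp$ is the $L^\infty$-orthogonal complement of $Y_*$, so $L^\infty\ge0$ there. If $W\in F^\perp$ and $L^\infty[W]=0$, the Cauchy–Schwarz inequality shows that $W$ is $L^\infty$-orthogonal to $F^\perp$. It is also $L^\infty$-orthogonal to $Y_*$, so it lies in the kernel. Hence $L^\infty[W]>0$ for every nonzero $W$ orthogonal to $F$ and $\chi$.

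Suppose the lemma fails. Then there are $\mu_n\to\mu_s$ and $W_n\perp\chi$ with $\|W_n\|=1$ and
$$L[W_n]+n|\langle W_n,F\rangle|^2\le1/n .$$
After extraction, $W_n$ converges to some $W\in X(\mathbb R)$, weakly in $X(J)$ for each bounded $J$. Its extension by zero converges weakly in $L^2(\mathbb R)$. The limit is orthogonal to $F$ and $\chi$.

Let $q_*=-\mathcal W''(v_s)/2>0$. Write
$$L[V]=L^+[V]-\int_I(q_*-q)_+|v|^2\,dx,$$
where $L^+$ is obtained by replacing $q$ with $\max\{q,q_*\}$ in (3). The form $L^+$ is coercive on $X(I)$, uniformly in $n$. By Lemma 2, the coefficients converge locally uniformly, and $(q_*-q)_+$ vanishes on $I$ outside a fixed bounded interval.

By Rellich's theorem, the last integral evaluated at $W_n$ converges to its analogue for $W$ and $L^\infty$. The coercivity of $L^+$ then forces $W\neq0$, and its weak lower semicontinuity gives $L^\infty[W]\le0$. This is a contradiction. ∎

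*Proof of the first item of Theorem 2.* By (18), $L^\infty[Y]=-\mathcal M''(c)<0$, so Lemma 3 applies with $F=-R^\infty$. By Lemma 2, $\|R-R^\infty\|_{L^2(I)}=O(\varepsilon\sqrt\ell)$ tends to zero. Hence there is $C_0$ such that
$$L[W]+C_0|\langle W,R\rangle|^2\ge\|W\|^2/C_0\qquad\text{whenever }\langle W,\chi\rangle=0.\tag{19}$$

Let $\xi\in(0,2\pi)$ and $\omega=A\sigma$, with $A$ to be chosen. As $\langle\psi,\chi\rangle\ne0$, each $V\in X_\xi$ is uniquely written $V=a\psi+W$ with $\langle W,\chi\rangle=0$. Put
$$\Lambda(W)=\langle W,R\rangle+\gamma(W)/A,\qquad H=\{V:\ A\sigma a=iC_0\Lambda(W)\}.$$
On the hyperplane $H$, formula (6) becomes
$$P(\omega)[V]=L[W]-A\sigma K[W]+2C_0|\Lambda(W)|^2 .$$
We have $2|\Lambda(W)|^2\ge|\langle W,R\rangle|^2-2A^{-2}|\gamma(W)|^2$ and $|\gamma(W)|\le C\|W\|$. So (7) and (19) give
$$P(\omega)[V]\ge\Big(\frac1{C_0}-\frac C{A^2}-\frac{A\,\varepsilon\,\Xi}{|b|}\Big)\|W\|^2 .$$
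First fix $A$ large. Since $\varepsilon\Xi\to0$ by Lemma 2, the bracket then exceeds $1/(2C_0)$ for $\mu$ close to $\mu_s$, whatever $\xi$. On $H$ we also have
$$\|V\|_\xi^2\le\|W\|^2+\sigma^2|a|^2\le C\|W\|^2 .$$
Thus (10) holds with $A$ and $\theta$ independent of $\xi$ and $\mu$.

Finally, the quantities (9) stay bounded if $G$ is taken to be a multiple of a fixed test function on which $L^\infty$ is negative. Proposition 1 concludes the proof. ∎

### 4.3 Instability in the soliton limit

We prove the second item of Theorem 2. Take $\xi=\pi$, so that $\|K\|\le C\ell$. The reflection $V(x)\mapsto V(-x)$ preserves $X_\pi$, commutes with $L$ and anticommutes with $K$.

The odd function $Y_1(x)=B^{-1}\int_0^xY$ is nonzero by (18). We choose $\chi$ not proportional to it. There is then a real odd test function $\chi_1$ with
$$\int\chi_1\cdot\chi=0,\qquad\int\chi_1\cdot Y_1\ne0 .$$
We set $\eta=\varepsilon^2\ell^2$, and recall that $\varepsilon$ is exponentially small in $\ell$.

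*Step 1. Approximate solutions.* Let $F$ be a smooth function with $|F|+|F_x|\le C(1+|x|)e^{-\nu|x|}$, and put $F^\sharp=\sum_j(-1)^jF(\cdot-j\Xi)\in X_\pi$. Extend $V\in X_\pi$ antiperiodically. Unfolding the sum and using Lemma 2, we get
$$\big|L(F^\sharp,V)-\langle(L^\infty F)^\sharp,V\rangle\big|\le C\int_{\mathbb R}(1+|x|)\min\{e^{-\nu|x|},\varepsilon^2\}\,(|V|+|v_x|)\,dx\le C\eta\,\|V\| .$$
Let $\Phi=(U_x^\infty)^\sharp$, $\Upsilon=Y^\sharp$ and $\rho=(R^\infty)^\sharp$. They are bounded in $X(I)$. The first is odd and the other two are even. By (18),
$$L\Phi=O(\eta),\qquad L\Upsilon=-\rho+O(\eta)\quad\text{in }X_\pi^*,\qquad K\Phi=i\rho .\tag{20}$$
Unfolding once more,
$$\langle\Upsilon,\rho\rangle=\sum_j(-1)^j\int_{\mathbb R}Y(x)\cdot R^\infty(x-j\Xi)\,dx=\mathcal M''(c)+O(\eta).\tag{21}$$

*Step 2. Reduction to a scalar equation.* Let $X'=\{W\in X_\pi:\langle W,\chi\rangle=0\}$. It contains all even elements of $X_\pi$, and $X_\pi=\mathbb C\Phi\oplus X'$.

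The ground state of the Sturm–Liouville operator of the solitary wave is even, so there is an even test function $Y_*$ with $L^\infty[Y_*]<0$. We apply Lemma 3 with it. The form $L$ is uniformly coercive on a hyperplane of $X'$ containing all odd elements of $X'$, and it is uniformly negative on $Y_*\in X'$. By the min-max principle, the restriction of $L$ to $X'$ has a uniformly bounded inverse.

It follows that the restriction of $P(\omega)$ to $X'$ has an inverse $\mathcal G(\omega)$ that is holomorphic and uniformly bounded on a disc $|\omega|\le1/(C\ell)$. The nonzero vector $\Phi-\mathcal G(\omega)P(\omega)\Phi$ lies in the kernel of $P(\omega)$ as soon as
$$d(\omega):=\big\langle P(\omega)\big(\Phi-\mathcal G(\omega)P(\omega)\Phi\big),\Phi\big\rangle$$
vanishes. By (20), and since $K[\Phi]=0$ by parity,
$$d(\omega)=d_1(\omega)-\omega^2d_2(\omega),\qquad d_2(\omega)=\langle\mathcal G(\omega)\rho,\rho\rangle,$$
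with $d_1=O(\eta)$ and $d_2=O(1)$ on the disc. By reflection, $d$ and $d_2$ are even.

Write $\mathcal G_0=\mathcal G(0)$. From (20), $\mathcal G_0\rho=-\Upsilon+O(\eta)$, so that $d_2(0)=-\mathcal M''(c)+O(\eta)$ by (21). The Neumann series shows that the coefficient of $\omega^2$ in $d_2$ is
$$\Gamma=\langle\mathcal G_0\varphi,\varphi\rangle,\qquad\varphi=K\mathcal G_0\rho .$$
Cauchy's estimates now yield, on half the disc,
$$d(\omega)=d(0)+\mathcal M''(c)\,\omega^2-\Gamma\omega^4+O\big(\eta\ell^2|\omega|^2+\ell^4|\omega|^6\big).\tag{22}$$

*Step 3. Signs of the coefficients.* We claim that
$$\Gamma\ge1/C,\qquad\varepsilon^2/C\le-d(0)\le C\eta .\tag{23}$$

The function $\varphi$ is odd, and $\varphi=-K\Upsilon+O(\eta\ell)$ in $L^2(I)$. Being odd, $K\Upsilon$ equals $iB^{-1}\int_0^x\Upsilon$, which converges locally uniformly to $iY_1$. Since $L$ is positive on odd elements of $X'$, the Cauchy–Schwarz inequality gives
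$$\Gamma=L[\mathcal G_0\varphi]\ge\frac{|\langle\varphi,\chi_1\rangle|^2}{L[\chi_1]}\ge\frac1C .$$

By the same positivity, $d(0)$ is the minimum of $L[\Phi+W]$ over odd $W\in X'$. Let $Z\in X_\pi$ be odd, of bounded norm, supported within distance one of $\pm\ell$, and with first component equal to $\pm1$ at $\pm\ell$. Then $L(Z,\psi)=2\varepsilon$. For a small fixed $t>0$,
$$L[\psi-t\varepsilon Z]=-4t\varepsilon^2+t^2\varepsilon^2L[Z]\le-\varepsilon^2/C .$$
Multiplying $\psi-t\varepsilon Z$ by $\langle\Phi,\chi\rangle/\langle\psi,\chi\rangle$, which tends to one, gives a competitor of the form $\Phi+W$. Together with $d(0)=d_1(0)=O(\eta)$, this proves (23).

*Step 4. Conclusion.* Suppose $\mathcal M''(c)=0$. Regard $d$ as a holomorphic function of $z=\omega^2$, and put $z_0=i\sqrt{|d(0)|/\Gamma}$. By (23), $|z_0|\le C\varepsilon\ell$. On the circle $|z-z_0|=|z_0|/2$,
$$|d(0)-\Gamma z^2|=\Gamma\,|z-z_0|\,|z+z_0|\ge\tfrac34|d(0)|\ge\varepsilon^2/C,$$
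whereas the remainder in (22) is $O(\varepsilon^3\ell^7)$. By Rouché's theorem, $d$ has a zero inside the circle. There $\operatorname{Im}z>0$, so $\omega$ is not real.

The case $\mathcal M''(c)<0$ is known [G97, BMR20], but also follows at once. The function $d$ is even and real on the real axis, hence real on the imaginary axis. By (22) and (23), $d(0)<0<d(i\sqrt\varepsilon)$, so $d$ has a nonzero purely imaginary root. This completes the proof of Theorem 2. ∎

## Appendix

### A. The Benjamin–Feir coefficient

Here $\langle\cdot\rangle$ denotes the mean over $(0,2\pi)$. Even periodic profiles of wavenumber $k$ are the critical points of $\langle\frac12k^2\kappa(v)v_y^2-\mathcal W(v)\rangle$. For $k$ near $k_0$, the Lyapunov–Schmidt method eliminates all Fourier coefficients of
$$v=v_0+a\cos y+\alpha+\beta\cos2y+\cdots$$
except $a$. It gives $\alpha,\beta=O(a^2)$, the remaining coefficients being $O(a^3)$. Up to a constant and to terms of order six, the functional equals
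$$\begin{aligned}&\tfrac14(\kappa_0k^2-\mathcal W_2)a^2+\tfrac1{64}(2\kappa_2k^2-\mathcal W_4)a^4-\tfrac12\mathcal W_2\alpha^2+\tfrac14(\kappa_1k^2-\mathcal W_3)\alpha a^2\\&\qquad+\tfrac14(4\kappa_0k^2-\mathcal W_2)\beta^2+\tfrac18(3\kappa_1k^2-\mathcal W_3)\beta a^2 .\end{aligned}\tag{24}$$
The reduced functional is even in $a$. It reads $\mathcal F(a,k)=\frac14(\kappa_0k^2-\mathcal W_2)a^2+\mathcal F_4(k)a^4+O(a^6)$, with
$$64\,\mathcal F_4(k_0)=2\kappa_2k_0^2-\mathcal W_4-\frac{(\mathcal W_3-3\kappa_1k_0^2)^2}{3\mathcal W_2}+\frac{2(\mathcal W_3-\kappa_1k_0^2)^2}{\mathcal W_2}.\tag{25}$$
Solving $a^{-1}\partial_a\mathcal F=0$ for $k$ at $a=\delta$ gives the family $(U_\delta,k_\delta)$ of §4.1.

For $s=\zeta=0$, the entry $\mathfrak a$ is the Schur complement of the Hessian of the functional. Thus
$$\mathfrak a=\partial_a^2\mathcal F(\delta,k_\delta)=8\mathcal F_4(k_0)\delta^2+O(\delta^4),$$
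and $D(0)$ is given by (25).

For general $s$ and $\zeta=0$, the entry $\mathfrak a$ is the critical value of $L[V]-s\langle V\rangle\cdot B^{-1}\langle V\rangle$ among real even $V$ whose first component has $\cos y$ coefficient one. After elimination of $u$, the terms depending on $s$ are $-(s/b)\langle v\rangle^2$ if $N=1$, and
$$-\frac{2s}b\langle v\rangle\langle g'(\underline v)v\rangle-\frac{s^2}{b^2}\big\langle1/\tau(\underline v)\big\rangle\langle v\rangle^2\qquad\text{if }N=2 .$$
At the critical point, $v=\cos y+\delta w+O(\delta^2)$. Put $\alpha=\langle w\rangle$. Then $\langle g'(\underline v)v\rangle=\delta(g_1\alpha+\frac12g_2)+O(\delta^2)$.

At order $\delta^2$, the terms depending on $s$ therefore involve only $\alpha$, which is not coupled to the other Fourier coefficients of $w$. Adding the contribution of $L$, read from (24), we find that the terms containing $\alpha$ are
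$$-\delta^2\Big(\big(\mathcal W_2+m(s)\big)\alpha^2+\big(\mathcal W_3-\kappa_1k_0^2+sg_2/b\big)\alpha\Big).$$
Taking the critical value in $\alpha$ shows that $D(s)$ is obtained from (25) by replacing its last term with
$$\frac{2(\mathcal W_3-\kappa_1k_0^2+sg_2/b)^2}{\mathcal W_2+m(s)} .$$
Since $m(s_g)=2\mathcal W_2+\varpi$ and $s_gg_2/b=\vartheta$, we conclude that $D(s_g)=\Delta$.

### B. Proof of Lemma 2

Let $v_1<v_s<v_2$ be the roots of $\mathcal W=\mu$ near $v_s$. The numbers $v_s-v_1$, $v_2-v_s$ and $\varepsilon=-\mathcal W'(v_2)$ are all comparable to $\sqrt{\mu_s-\mu}$, and $v^s-v_3=O(\varepsilon^2)$.

Fix $v_*$ slightly above $v_s$. On $[v_2,v_*]$,
$$2(\mu-\mathcal W(v))/\kappa(v)=(v-v_1)(v-v_2)\big(\nu^2+O(v-v_s)\big).$$
Integrating (2) gives
$$\nu(\ell-x)=\ln\frac{\underline v(x)-v_s}{\varepsilon}+O(1)$$
at those $x\in[0,\ell]$ where $\underline v(x)\le v_*$. The profile goes from $v_3$ to $v_*$ over a bounded length, so the formula holds on all of $[0,\ell]$.

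At $x=0$ it shows that $\varepsilon$ is comparable to $e^{-\nu\ell}$. It then gives $\underline v-v_s=O(e^{-\nu x})$ on $[0,\ell]$. The same bound holds for $\underline v_x$ by (2), and for $\underline v_{xx}$ by the equation
$$\kappa(v)v_{xx}+\tfrac12\kappa'(v)v_x^2+\mathcal W'(v)=0 .$$
Both $\underline v$ and $v^\infty$ solve this equation. Their difference $w$ therefore satisfies, on $[0,\ell]$,
$$w_{xx}=\nu^2w+O(e^{-\nu x})(|w|+|w_x|),\qquad w(0)=O(\varepsilon^2),\qquad w_x(0)=0 .$$
Gronwall's lemma applied to $\nu|w|+|w_x|$ bounds $w$ and $w_x$, hence $w_{xx}$, by $C\varepsilon^2e^{\nu x}$.

On $[\ell,2\ell]$, both $\underline v-v_s$ and $v^\infty-v_s$, with two derivatives, are $O(e^{-\nu(2\ell-x)})=O(\varepsilon^2e^{\nu x})$. Beyond $2\ell$, boundedness suffices. We conclude by evenness and by the relation $u=g(v)$. ∎

## References

[AR] C. Audiard, L. M. Rodrigues, *About plane periodic waves of the nonlinear Schrödinger equations*, Bull. Soc. Math. France 150 (2022).

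[ARS] C. Audiard, L. M. Rodrigues, C. Sun, *Linear asymptotic stability of small-amplitude periodic waves of the generalized Korteweg–de Vries equations*, Proc. Amer. Math. Soc. 152 (2024).

[BMR16] S. Benzoni-Gavage, C. Mietka, L. M. Rodrigues, *Co-periodic stability of periodic waves in some Hamiltonian PDEs*, Nonlinearity 29 (2016).

[BMR20] S. Benzoni-Gavage, C. Mietka, L. M. Rodrigues, *Stability of periodic waves in Hamiltonian PDEs of either long wavelength or small amplitude*, Indiana Univ. Math. J. 69 (2020); arXiv:1710.03936.

[BMR21] S. Benzoni-Gavage, C. Mietka, L. M. Rodrigues, *Modulated equations of Hamiltonian PDEs and dispersive shocks*, Nonlinearity 34 (2021).

[BNR] S. Benzoni-Gavage, P. Noble, L. M. Rodrigues, *Slow modulations of periodic waves in Hamiltonian PDEs, with application to capillary fluids*, J. Nonlinear Sci. 24 (2014).

[BD] N. Bottman, B. Deconinck, *KdV cnoidal waves are spectrally stable*, Discrete Contin. Dyn. Syst. 25 (2009).

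[BdR] E. Bukieda, B. de Rijk, *Nonlinear stability of periodic waves in the Korteweg–de Vries equation under localized perturbations*, arXiv:2607.08401 (2026).

[CCP] A. Comech, S. Cuccagna, D. Pelinovsky, *Nonlinear instability of a critical traveling wave in the generalized Korteweg–de Vries equation*, SIAM J. Math. Anal. 39 (2007).

[C] T. Courant, *Instability of two-pulse periodic waves with long wavelength in some Hamiltonian PDEs*, arXiv:2602.17317 (2026).

[DK] B. Deconinck, T. Kapitula, *The orbital stability of the cnoidal waves of the Korteweg–de Vries equation*, Phys. Lett. A 374 (2010).

[GH] T. Gallay, M. Hărăguş, *Stability of small periodic waves for the nonlinear Schrödinger equation*, J. Differential Equations 234 (2007).

[G93] R. A. Gardner, *On the structure of the spectra of periodic travelling waves*, J. Math. Pures Appl. 72 (1993).

[G97] R. A. Gardner, *Spectral analysis of long wavelength periodic waves and applications*, J. Reine Angew. Math. 491 (1997).

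[GSS] M. Grillakis, J. Shatah, W. Strauss, *Stability theory of solitary waves in the presence of symmetry I*, J. Funct. Anal. 74 (1987).

[HK] M. Hărăguş, T. Kapitula, *On the spectra of periodic waves for infinite-dimensional Hamiltonian systems*, Physica D 237 (2008).

[HLP] M. Hărăguş, J. Li, D. Pelinovsky, *Counting unstable eigenvalues in Hamiltonian spectral problems via commuting operators*, Comm. Math. Phys. 354 (2017).

[JNRZ] M. A. Johnson, P. Noble, L. M. Rodrigues, K. Zumbrun, *Behavior of periodic solutions of viscous conservation laws under localized and nonlocalized perturbations*, Invent. Math. 197 (2014).

[KM] R. Kollár, P. D. Miller, *Graphical Krein signature theory and Evans–Krein functions*, SIAM Rev. 56 (2014).

[L] H. Langer, *Spectral functions of definitizable operators in Krein spaces*, Lecture Notes in Math. 948, Springer (1982).

[PS] R. Parker, B. Sandstede, *Periodic multi-pulses and spectral stability in Hamiltonian PDEs with symmetry*, arXiv:2010.05728.

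[R] L. M. Rodrigues, *Linear asymptotic stability and modulation behavior near periodic waves of the Korteweg–de Vries equation*, J. Funct. Anal. 274 (2018).

[SS] B. Sandstede, A. Scheel, *On the stability of periodic travelling waves with large spatial period*, J. Differential Equations 172 (2001).

[YZ] Z. Yang, K. Zumbrun, *Convergence as period goes to infinity of spectra of periodic traveling waves toward essential spectra of a homoclinic limit*, J. Math. Pures Appl. 132 (2019).
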